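\documentclass{amsart}
\usepackage{amssymb}

\title{The Fluctuations of a Typical Square Ice Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Open Question}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\Hs}{{\mathcal H}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\up}{{\uparrow}}

\begin{document}

\begin{abstract}
By means of an exact sum-of-squares identity, we show that the height
function of square ice has Gaussian free field fluctuations at every
non-extreme slope.  In any bounded Lipschitz domain, with boundary
values drawn from the Gibbs measure of that slope, the centered height
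function converges to an anisotropic free field with Dirichlet
boundary conditions.  In the whole plane we obtain convergence outside
a sparse set of scales.  The identity is built on the tower moves of
Luby, Randall, and Sinclair, and it expresses every variance as an
energy in an electrical network.  We homogenize that network, following
the strategy of Naddaf and Spencer for real-valued surfaces.  The proof
uses no determinants, Bethe ansatz, or reflection positivity.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec-intro}

We will prove that a uniformly random square ice surface of any
non-extreme slope fluctuates on large scales like a Gaussian free
field.  The proof comes from a correspondence between variances of the
surface and energies in an electrical network.

A {\it height function} is a map $h:\Z^2\to\Z$ with
$h(x)\equiv x_1+x_2 \pmod 2$ whose values at neighboring vertices
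differ by exactly $1$.  Orient each dual edge so that the larger
height is on its left.  Two arrows then enter each dual vertex and two
leave it, which is the ice rule.  Giving all configurations the same
weight defines {\it square ice}, the six-vertex model with $a=b=c=1$.

Square ice is a close relative of boxed plane partitions.  Cohn,
Larsen, and Propp \cite{CLP} found the shape of a typical boxed plane
partition by encoding it as a triangular array that increases weakly
along one family of diagonals and strictly along the other.  If we ask
instead for weak increase along both families and strict increase
along rows, then the arrays record the descents of square ice height
functions, and those with top row $1,2,\dots,n$ correspond to
alternating sign matrices.  Limit shapes still exist \cite{Sh}, and
the arctic curve of alternating sign matrices is known \cite{Ag}.

Once a limit shape is known to exist, the next problem is to describe
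the fluctuations around it.  For plane partitions and other dimer
models the answer is the Gaussian free field \cite{Ke,KOS,Pe,Hu}, and
the proofs depend on exact solvability.  The same answer has long been
expected for integer-valued surfaces that have no determinantal
structure.  Giuliani, Mastropietro, and Toninelli \cite{GMT} proved it
for small perturbations of the dimer model, including tilted ones.
Duminil-Copin, Kozlowski, Lammers, and Manolescu \cite{DKLM} proved it
for the six-vertex model with $a=b=1$ and $\sqrt3\le c\le2$ at slope
zero.  For square ice at slope zero, delocalization was proved in
\cite{CPST} and logarithmic growth of the variance in \cite{DHLRR}.
The arguments at slope zero use symmetries that a tilt destroys,
whereas a limit shape is tilted at a typical point.  We know of no
earlier free field limit for a tilted six-vertex model outside the
perturbative regime.

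To state our results we need some notation.  We identify height
functions that differ by a constant.  A probability measure on them is
a {\it Gibbs measure} if, for each finite $\Lambda\subset\Z^2$, the
conditional law of $h$ given its values off $\Lambda$ is uniform.
Write $\E_\Lambda$ for the corresponding conditional expectation.  We
use the following theorem of Sheffield
\cite[Chapters 6 and 9, in particular Theorem 9.1.1]{Sh}: for each
$s\in(-1,1)^2$ there is exactly one translation-invariant ergodic
Gibbs measure $\mu_s$ with $\E[h(x)-h(0)]=s\cdot x$, and it is tail
trivial.

For $\psi\in C_c^\infty(\R^2)$ and real $N\ge2$, set
$$
X_N(\psi)=\int\psi(y)\,h(\lfloor Ny\rfloor)\,dy.
$$
Notice that the heights are not rescaled.  Given a positive definite
matrix $A$ and an open set $U$, set
$$
\sigma_U(\psi)^2=\sup_{u\in C_c^\infty(U)}
\left(2\int\psi u-\int\nabla u\cdot A\nabla u\right).
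$$
This is the variance at $\psi$ of the Gaussian free field whose
covariance is the Dirichlet Green function of $-\nabla\cdot A\nabla$
on $U$.

\begin{thm}
\label{mainthm}
For every $s\in(-1,1)^2$ there is a positive definite matrix $A=A(s)$
with the following property.  Let $U$ be a bounded Lipschitz domain,
let $\Lambda_N=NU\cap\Z^2$, and let $\psi\in C_c^\infty(U)$.  Under
$\mu_s$, the random variable
$$
Z_N=X_N(\psi)-\E_{\Lambda_N}X_N(\psi)
$$
satisfies $\E Z_N^2\to\sigma_U(\psi)^2$ as $N\to\infty$.  Its
conditional law, given the heights off $\Lambda_N$, converges in
probability to the centered Gaussian law of that variance.
\end{thm}

Since $Z_N$ is linear in $\psi$, the theorem gives joint convergence
for any finite family of test functions.  There is also a version
without conditioning.

\begin{thm}
\label{plane}
Let $\psi\in C_c^\infty(\R^2)$ have integral $0$.  There is a set
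$\mathcal E\subset[2,\infty)$ with
$$
\int_{\mathcal E}\frac{dN}{N\log N}<\infty
$$
such that under $\mu_s$, as $N\to\infty$ outside $\mathcal E$, the
variable $X_N(\psi)-\E X_N(\psi)$ converges in law, together with its
variance, to the centered Gaussian of variance $\sigma_{\R^2}(\psi)^2$.
The matrix $A$ is the one in Theorem~\ref{mainthm}.
\end{thm}

The set $\mathcal E$ has logarithmic density zero, and one such set
serves any finite-dimensional space of test functions.  We believe it
is unnecessary but have not been able to remove it.  We also obtain
$A$ only as the solution of a variational problem, and we do not treat
the boundary conditions of alternating sign matrices themselves.  See
Section~\ref{sec-conj}.

Our overall strategy is the one developed for real-valued surfaces
with convex interactions by Naddaf and Spencer \cite{NS} and extended
in \cite{GOS,Mi}.  There the Helffer--Sj\"ostrand formula \cite{HS}
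writes covariances in terms of a random walk in a moving environment,
which one homogenizes as in \cite{KV}.  That formula comes from
differentiating with respect to the heights, so it is not available
for integer heights.

What replaces differentiation here is the family of tower moves
introduced for sampling purposes by Luby, Randall, and Sinclair
\cite{LRS}.  They observed that under these moves the volume between
two coupled surfaces does not grow on average, a fact exploited for
tilings in \cite{Wi,LT}.  In Section~\ref{sec-formula} we strengthen
their observation to an exact Helffer--Sj\"ostrand formula.
Sections~\ref{sec-setup} and~\ref{sec-analysis} homogenize the
resulting network, by way of a description of closed forms in the
spirit of Varadhan \cite{Va}.  Section~\ref{sec-typical} finishes with
Stein's method.

\section{The Sum-of-Squares Formula}
\label{sec-formula}

Fix $s$ and write $\mu=\mu_s$.  The letters $c$ and $C$ denote positive
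constants that do not depend on the scale, and $|x|$ is the $\ell^1$
norm.  The Gibbs property implies that adding a fixed finitely
supported function to $h$ preserves $\mu$, on the event that the result
is a height function.  We use this constantly.  In the appendix we
prove that
\begin{equation}
\label{runs}
\mu\bigl(h(y)-h(x)=|x-y|\bigr)\le e^{-c|x-y|}.
\end{equation}
In particular, monotone runs of $h$ along rows and columns are finite,
and their lengths have exponential tails.

A {\it tower} is a non-empty finite set $T$ of consecutive vertices in
a row or column.  It is {\it raisable} in $h$ if $h$ is monotone along
$T$ and every edge leaving $T$ goes up.  Then $h^T=h+2\cdot1_T$ is a
height function, in which we call $T$ {\it lowerable}.  The pair
$m=(h,T)$ is a {\it move} from $h$ to $h^T$, and it is {\it single} if
$|T|=1$.  Set $r_T=2$ if $|T|=1$ and $r_T=1$ otherwise.

Suppose $x$ has exactly one lower neighbor.  Both side neighbors of
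that lower neighbor are then higher than it, and we can continue down
in a straight line until we reach a local minimum.  Thus $x$ is the top
of exactly one raisable tower.  A local minimum is a raisable tower by
itself, and a vertex with two or more lower neighbors is the top of
none.  Together with the same facts for $-h$, this gives
\begin{equation}
\label{laplace}
\sum_{\substack{T\text{ raisable}\\ \text{with top }x}}r_T
\;-\sum_{\substack{T\text{ lowerable}\\ \text{with bottom }x}}r_T
\;=\;\frac12\sum_{y\sim x}\bigl(h(y)-h(x)\bigr).
\end{equation}

Let $\Lambda$ be finite.  For a function $\eta$ on moves, define its
divergence by
$$
\delta\eta(h)=\sum_{T\subset\Lambda\text{ lowerable}}r_T\,\eta(h-2\cdot1_T,T)
-\sum_{T\subset\Lambda\text{ raisable}}r_T\,\eta(h,T).
$$
From now on, unqualified sums over $T$ run over raisable towers.
Summation by parts gives, for every function $F$,
\begin{equation}
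\label{parts}
\E_\Lambda[F\,\delta\eta]=\E_\Lambda\sum_{T\subset\Lambda}
r_T\,\eta(h,T)\bigl(F(h^T)-F(h)\bigr).
\end{equation}
Call $\eta$ {\it exact} if $\eta(h,T)=(f(h^T)-f(h))/|T|$ for some $f$.
The constant $1$ is exact, since we can take $f$ to be half the sum of
the heights in $\Lambda$.

We will make the moves into the nodes of a network, whose edges we call
{\it bonds}.  Each bond $\beta$ will have a conductance $c_\beta>0$ and
a finite {\it support}, which contains the towers of its two moves and
every vertex where their height functions differ.  For a bond from $m$
to $m'$, write $D\eta(\beta)=\eta(m')-\eta(m)$.

\begin{prop}
\label{formula}
There are a translation-invariant network on the moves and, for each
finite $\Lambda$, a function $k_\Lambda\ge0$ such that the energy
$$
\D_\Lambda(\eta)=\E\sum_{T\subset\Lambda}\Biggl(\frac12
\sum_{\substack{\beta\text{ at }(h,T)\\ \text{supported in }\Lambda}}
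c_\beta\,D\eta(\beta)^2+k_\Lambda(h,T)\,\eta(h,T)^2\Biggr)
$$
satisfies $\E(\delta\eta)^2\le\D_\Lambda(\eta)$, with equality when
$\eta$ is exact.  Moreover:
\begin{enumerate}
\item[(a)] If $T$ and $T'$ are disjoint and raisable in $h$, a
{\em parallel} bond of conductance $r_Tr_{T'}|T|/|T'|$ and support
$T\cup T'$ joins $(h,T)$ to $(h^{T'},T)$.  Every other bond is
{\em near}: its support is a connected union of two towers, its
conductance is at most $C$ times the size of its support, and its two
height functions differ by raising or lowering at most two towers.
\item[(b)] Two successive single moves at adjacent vertices are joined
by a bond of conductance $2$.  If $|T|\ge2$ and $x$ is the bottom of
$T$, then $(h,T)$ is joined to $(h^{\{x\}},T\setminus\{x\})$.
\item[(c)] We have $k_\Lambda\ge2$ at single moves adjacent to
$\Lambda^c$.  Always $k_\Lambda(h,T)\le C|\Lambda|$, and it vanishes
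unless $T$ is adjacent to $\Lambda^c$ or touches a monotone run of $h$
or $h^T$ that reaches $\Lambda^c$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix the heights off $\Lambda$, and regard $\sum_h\delta\eta(h)^2$ as a
quadratic form in the finitely many values of $\eta$.  Two moves with
towers $T,T'$ have coefficient $2r_Tr_{T'}$ if they share their start
or their end, and $-2r_Tr_{T'}$ if one ends where the other starts.  We
will add squares of linear forms that vanish for exact $\eta$, so as to
leave no positive off-diagonal coefficient.

Two disjoint raisable towers cannot be adjacent, so they can be raised
in either order.  Two raisable towers that meet have the same bottom,
and either they are nested or they meet only there.  The same holds
for lowerable towers, with top in place of bottom.  Hence each
positive coefficient belongs to exactly one configuration of the
following three kinds.  We use the same letter for a move and for the
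value of $\eta$ on it.

{\it Squares.}  For disjoint raisable $T,T'$, let $a=(h,T)$,
$b=(h,T')$, $a'=(h^{T'},T)$, and $b'=(h^T,T')$.  Their cross terms add
up to $2r_Tr_{T'}(a-a')(b-b')$.  Add
$$
\frac{r_Tr_{T'}}{|T||T'|}\bigl(|T|(a-a')-|T'|(b-b')\bigr)^2.
$$
This cancels those cross terms and creates the parallel bonds $aa'$ and
$bb'$.

{\it Triangles.}  Suppose $a=(h,T)$, $b=(h^T,T')$, and
$d=(h,T\cup T')$ are moves, and let $p=|T|$ and $q=|T'|$.  Their cross
terms are $2r_Tad+2r_{T'}bd-2r_Tr_{T'}ab$.  Add
$$
\frac{r_Tr_{T'}}{(p+q)\min(p,q)}\bigl((p+q)d-pa-qb\bigr)^2.
$$
The coefficients of $ad$ and $bd$ each drop by at least $2r_Tr_{T'}$,
so they become non-positive, and that of $bd$ is negative when $p=1$.
The coefficient of $ab$ becomes $-2r_Tr_{T'}\min(p,q)/(p+q)$.

{\it Forks.}  Suppose raisable towers $T,T'$ meet only at their bottom,
with $|T|=p+1$, $|T'|=q+1$, and $p,q\ge1$.  Let $a=(h,T)$, $b=(h,T')$,
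$a'=(h^{T'},T\setminus T')$, and $b'=(h^T,T'\setminus T)$.  Add
$$
\frac1{(p+1)(q+1)}\bigl((p+1)a+qb'-(q+1)b-pa'\bigr)^2.
$$
This cancels the term $2ab$.  The only positive cross terms it creates
are $\frac{2q}{q+1}ab'$ and $\frac{2p}{p+1}ba'$.  Each of these two
pairs consists of successive moves with adjacent towers, and so had
coefficient at most $-2$ to begin with.  Forks of lowerable towers are
treated in the same way.

A pair of successive moves with adjacent towers receives a positive
contribution at most once.  Indeed, the heights on the union of the two
towers form a monotone run in a triangle, a V in a fork of raisable
towers, and an inverted V in a fork of lowerable towers, and in each
case the pair determines the configuration.

The resulting form $Q$ has no positive off-diagonal coefficient.  Turn
each remaining negative term $-2c_\beta\,ab$ into a bond of conductance
$c_\beta$, supported on the towers of the configuration or pair that
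produced it.  Then
$$
Q(\eta)=\sum_\beta c_\beta D\eta(\beta)^2+\sum_m k_\Lambda(m)\eta(m)^2,
$$
where $k_\Lambda$ gives the row sums of the matrix of $Q$.  Statements
(a) and (b) can be read off from the construction.

It remains to compute the row sums.  The added linear forms vanish on
the constant $1$, so by \eqref{parts},
$$
k_\Lambda(h,T)=r_T\bigl(\delta1(h^T)-\delta1(h)\bigr).
$$
Summing \eqref{laplace} over $\Lambda$ gives
$$
\delta1(h)=-\frac12\sum_{x\in\Lambda}\sum_{y\sim x}\bigl(h(y)-h(x)\bigr)+K^+(h)-K^-(h).
$$
Here $K^+$ counts the raisable towers that have their top in $\Lambda$
but are not contained in $\Lambda$, and $K^-$ counts the lowerable
towers that have their bottom in $\Lambda$ but are not contained in it.

Raise a single vertex $x\in\Lambda$.  The first term grows by the
number of neighbors of $x$ outside $\Lambda$.  A tower counted by $K^+$
either stays raisable or loses its bottom vertex $x$, and in both cases
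it is still counted.  So $K^+$ does not decrease, and symmetrically
$K^-$ does not increase.  Every move is a succession of single moves,
so $k_\Lambda\ge0$, and (c) follows from the same formula.
\end{proof}

\section{Setting up the Cell Problem}
\label{sec-setup}

A node of our network specifies a whole surface as well as a place on
it, and crossing a bond usually changes the surface.  We first convert
a function on the network into a function on $\Z^2$ for each fixed
surface.

Let $S^\pm(x)=\{y:h(y)=h(x)\pm|x-y|\}$.  In order to raise $x$, one
must raise exactly the vertices of $S^-(x)$.  The appendix shows that
for every $\alpha>0$,
\begin{equation}
\label{shapes}
\sum_S|S|^2\,\mu\bigl(S^\pm(0)=S\bigr)^\alpha<\infty .
\end{equation}

It helps to view a surface as a pile of {\it bricks} $(x,t)$, with
$t\equiv x_1+x_2\pmod2$.  Order the bricks by $(x,t)\le(y,t')$ if
$t'-t\ge|x-y|$.  A height function corresponds to the order ideal
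$I=\{(x,t):t\le h(x)\}$, and a single move adds one brick.  Let $\dn b$
and $\up b$ be the sets of bricks weakly below and weakly above $b$.
Let $m_b$ be the single move that adds $b$ to
$$
I_b=(I\cup\dn b)\setminus\up b.
$$

Let $e=\{x,y\}$ be an edge of $\Z^2$.  Suppose $b$ is $(x,h(x))$ or
$(x,h(x)+2)$, that $b'$ is one of the two analogous bricks over $y$,
and that $b'$ covers $b$.  We define a path $\gamma$ of bonds from
$m_b$ to $m_{b'}$.  Let $J=(I\cup\dn b')\setminus\up b$.  Go from $I_b$
to $J$ one brick at a time.  The brick $b$ can be added at every stage,
so these steps are parallel bonds.  Next pass from the move that adds
$b$ to $J$ to the move that adds $b'$ to $J\cup\{b\}$.  Finally go from
$J\cup\{b\}$ to $I_{b'}$ by parallel bonds.

The bricks involved, other than $b$ and $b'$, lie over $S^-(y)$ or
$S^+(x)$.  For each of the boundedly many choices of $b$ and $b'$, we
let the order of the steps depend only on the {\it type}
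$\tau=(S^\pm(x),S^\pm(y))$, in a translation-invariant way.  Let
$\mu(\tau)$ be the probability of the type $\tau$, and define a
stationary random weight by
$$
W_e=\mu(\tau)^{-1/10}.
$$
Let $n_\tau$ be the total size of the four sets in $\tau$.  Since
$\mu(\tau)$ is at most the geometric mean of their four probabilities,
\eqref{shapes} gives $\sum_\tau n_\tau^2\mu(\tau)^\alpha<\infty$ for
all $\alpha>0$.  In particular $W_e\in L^6(\mu)$.

\begin{prop}
\label{paths}
For every antisymmetric function $\Theta$ on oriented bonds,
$$
\E\Biggl[W_e^{-2}\Bigl(\sum_{\beta\in\gamma}|\Theta(\beta)|\Bigr)^2\Biggr]
\le C\,\E\sum_\beta c_\beta\Theta(\beta)^2,
$$
where the last sum is over the bonds at the single moves $(h,\{x\})$
and $(h,\{y\})$.
\end{prop}

\begin{proof}
For a fixed type and choice of bricks, $\gamma$ has at most $Cn_\tau$
bonds, each of conductance at least $2$.  Its $j$-th bond is obtained
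by adding a fixed function to $h$, which preserves $\mu$.  So the type
$\tau$ contributes at most $Cn_\tau^2\mu(\tau)^{1/5}$ times the
expectation on the right.  Sum over $\tau$.
\end{proof}

Now let $\Lambda$ be finite.  Let $h_{\min}$ and $h_{\max}$ be the
lowest and highest height functions that agree with $h$ off $\Lambda$,
and call $x\in\Lambda$ {\it frozen} if $h_{\min}(x)=h_{\max}(x)$.
Given $\eta$, set $v(x)=0$ if $x$ is frozen or lies outside $\Lambda$,
and otherwise set
\begin{equation}
\label{vdef}
v(x)=\eta(m_b),\qquad b=\bigl(x,\min(h(x)+2,h_{\max}(x))\bigr).
\end{equation}
These bricks lie between $h_{\min}$ and $h_{\max}$, so the paths
joining them use only bonds supported in $\Lambda$.  Write $\nabla_ev$
for the increment of $v$ along $e$, redefined to be $0$ if $e$ has a
frozen endpoint.  By Proposition~\ref{paths}, and by
Proposition~\ref{formula}(c) for the edges that leave $\Lambda$,
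\begin{equation}
\label{grad}
\sum_e\E\bigl[W_e^{-2}(\nabla_ev)^2\bigr]\le C\,\D_\Lambda(\eta),
\qquad
\sum_e\|\nabla_ev\|_{L^{3/2}(\mu)}^2\le C\,\D_\Lambda(\eta).
\end{equation}
The second bound follows from the first by H\"older's inequality.  If
$\eta$ is exact, then raising a tower one vertex at a time shows that
\begin{equation}
\label{average}
\eta(h,T)=\frac1{|T|}\sum_{x\in T}v(x)\qquad(T\subset\Lambda).
\end{equation}

We can now define $A$.  The {\it position} $x(m)$ of a move is the top
of its tower, so each $h$ has at most one move at each position.  Let
$\Hs$ be the Hilbert space of translation-invariant functions $\Theta$
on oriented bonds, with
$$
\|\Theta\|^2=\frac12\,\E\sum_\beta c_\beta\Theta(\beta)^2,
$$
where $\beta$ runs over the bonds leaving the move of $h$ at position
$0$.  By \eqref{runs}, the near bonds whose support has size $n$ have
total mass $O(e^{-cn})$ for this measure.  The displacement $Dx$
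vanishes on parallel bonds, so its coordinates lie in $\Hs$.

A {\it corrector} is a translation-invariant function $\chi$ on moves
that, for some $L$, vanishes when $|T|>L$ and depends only on the
height differences within distance $L$ of $T$.  Let $\G\subset\Hs$ be
the closure of the gradients $D\chi$ of correctors.  The {\it cell
problem} is to minimize
$$
a(\xi)=\min_{\Theta\in\G}\|\xi\cdot Dx+\Theta\|^2\qquad(\xi\in\R^2).
$$
This is a quadratic form in $\xi$.  Set
\begin{equation}
\label{Adef}
\varrho_x=\sum_{T\ni x}2r_T,\qquad\bar\varrho=\E\varrho_0,\qquad
\xi\cdot A\xi=a(\xi)/\bar\varrho^{\,2}.
\end{equation}
By \eqref{runs}, $\varrho_x$ has all moments.  We have $\bar\varrho>0$
because the finite set $S^-(0)$ contains a local minimum of $h$.

Call $\Theta\in\Hs$ {\it closed} if almost surely its sum along every
closed path of bonds vanishes.  By Proposition~\ref{formula}(b) and the
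paths $\gamma$, all the moves starting at $h$ and all the moves
$m_{(x,h(x)+2)}$ lie in one component of the network.  On it we have
$\Theta=D\eta$, with $\eta$ determined up to a constant.  Put
$v(x)=\eta(m_{(x,h(x)+2)})$.  By Proposition~\ref{paths} the increments
of $v$ are stationary and integrable, and
$$
\E[v(x)-v(0)]=\xi\cdot x\qquad\text{with}\quad|\xi|\le C\|\Theta\|.
$$
We call $\xi$ the {\it tilt} of $\Theta$.  Since $\xi\cdot Dx+D\chi$ is
closed with tilt $\xi$, we have $a(\xi)\ge c|\xi|^2$.  Thus $A$ is
positive definite.

\section{Analyzing the Cell Problem}
\label{sec-analysis}

Correctors are local, but the functions whose energy we must bound from
below are not.  In this section we show that nothing is gained by
giving up locality.

\begin{prop}
\label{closed}
If $\Theta$ is closed with tilt $\xi$, then $\Theta-\xi\cdot Dx\in\G$.
In particular, $\|\Theta\|^2\ge a(\xi)$.
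\end{prop}

\begin{proof}
Bonds come in countably many shapes, each of finite mass.  A sequence
that is bounded in $\Hs$ and converges in measure on each shape
converges weakly, and $\G$ is weakly closed.  We will use this twice.

{\it Step 1: if $\chi$ is bounded and translation-invariant, and
$D\chi\in\Hs$, then $D\chi\in\G$.}
Parallel bonds do not change the tower, and near bonds have finite
total mass.  By dominated convergence we may therefore assume that
$\chi$ vanishes when $|T|>L$.  Let $g(h)$ be its value at the move with
position $0$, or $0$ if there is none.  Let $\F_n$ be generated by the
height differences in $[-n,n]^2$, and for large $R$ set
$$
g_n=\E[g\mid\F_n],\qquad\tilde g_R=\frac1R\sum_{n=R}^{2R-1}g_n .
$$
The $\tilde g_R$ define uniformly bounded correctors that converge to
$\chi$.  We need only bound their energy on parallel bonds.

Consider the parallel bond that raises or lowers $T'$.  If $T'$ and its
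neighbors lie in $[-n,n]^2$, then $Dg_n=\E[Dg\mid\F_n]$.  By Jensen's
inequality these terms contribute at most $C\|D\chi\|^2$.  If $T'$
misses $[-n,n]^2$, then $Dg_n=0$.  The remaining $O(|T'|)$ values of
$n$ contribute $O(|T'|/R)$ to $D\tilde g_R$, and only when $T'$ meets
$[-2R,2R]^2$.  That box has area $O(R^2)$, so by \eqref{runs} their
total energy is $O(1)$.

{\it Step 2: approximation by bounded functions.}
We may assume $\xi=0$.  Write $\Theta=D\eta$ and define $v$ as at the
end of Section~\ref{sec-setup}.  The mean ergodic theorem gives
\begin{equation}
\label{sublinear}
\E|v(x)-v(0)|=o(|x|).
\end{equation}
(The limit of $(v(ne_i)-v(0))/n$ is invariant under both coordinate
shifts, so it is the constant $\xi_i=0$.)  Let $M(h)$ be the set of
local minima of $h$.  For $x\in M(h)$ we have $v(x)=\eta(h,\{x\})$.

Choose a Lipschitz function $\rho$ with
$1_{[-1,1]^2}\le\rho\le1_{[-2,2]^2}$, and set
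$\rho_R(x)=R^{-2}\rho(x/R)$.  Let $\theta_R$ denote truncation to
$[-R,R]$.  Let $w_x=r_T|T|$ for the raisable tower with top $x$, or $0$
if there is none.  Choose a compactly supported Lipschitz function
$\zeta$ with values in $[0,1]$ that equals $1$ near $\E w_0\int\rho$.
For a move $m$ starting at $h$, define
\begin{align*}
\zeta_R(m)&=\zeta\Bigl(\sum_x\rho_{4R}(x-x(m))\,w_x\Bigr),\\
\chi_R(m)&=\zeta_R(m)\sum_{x\in M(h)}\rho_R(x-x(m))\,
\theta_R\bigl(\eta(m)-\eta(h,\{x\})\bigr).
\end{align*}
Then $\chi_R$ is translation-invariant and $|\chi_R|\le CR$.  We claim
that $D\chi_R$ is bounded in $\Hs$ and converges in measure on each
shape of bond to $\kappa\Theta$, where
$\kappa=\mu(0\in M(h))\int\rho>0$.  By Step~1 this will finish the
proof.

Along a bond from a move at position $0$, with height functions $h$ and
$h'$, the change in $\chi_R$ has five sources.

(i) {\it The change in $\eta(m)$.}  Its effect is at most $C|\Theta|$.
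It converges in measure to $\kappa\Theta$, because $\zeta_R=1$ with
probability tending to $1$, and because by \eqref{sublinear} the
truncation affects only a vanishing fraction of the $x$.

(ii) {\it The shift of $\rho_R$.}  Its effect is at most $C|Dx|$, and
it tends to $0$ in measure by \eqref{sublinear}.

(iii) {\it Local minima on or next to the towers that are raised or
lowered.}  If these towers have $n$ vertices, the effect is at most
$Cn/R$.  For a parallel bond it vanishes unless the tower comes within
distance $CR$ of the origin.  As in Step~1, the energy is $O(1)$.

(iv) {\it The change in $\zeta_R$.}  Its effect is at most
$$
CR\sum_x\rho_{4R}(x)\,|w_x(h')-w_x(h)|
+CR\sum_x|\rho_{4R}(x-Dx)-\rho_{4R}(x)|\,w_x(h').
$$
The sum $\sum_x|w_x(h')-w_x(h)|$ is bounded by a polynomial in the
lengths of the monotone runs that touch the changed towers, so the
first term is handled like (iii).  The second term is $O(|Dx|)$ times a
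weighted average of the $w_x$, which has bounded moments.  So the
energy is again $O(1)$.  On a fixed shape of bond, the effect vanishes
with probability tending to $1$.

(v) {\it The change in $\eta(h,\{x\})$ at the remaining local minima.}
When $h'$ comes from raising or lowering one tower $T'$, this change is
the value $\Theta(x;T')$ of $\Theta$ on a parallel bond at $(h,\{x\})$.
The square of its effect is at most
$$
C\zeta_R(m)^2\sum_x\rho_R(x)\,\Theta(x;T')^2 .
$$
For fixed $T'$, translation invariance bounds the expectation of this
by $C|T'|R^{-2}\|\Theta\|^2$.  This gives convergence to $0$ in
measure.  It also bounds the energy on near bonds with support smaller
than $\log^2R$, each of which changes at most two towers.  On larger
near bonds we use the trivial bound $CR$ and their mass
$O(e^{-c\log^2R})$.

For parallel bonds, set
$q_x=\sum_{T'}r_{T'}|T'|^{-1}\Theta(x;T')^2$, so that
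$\E q_0\le\|\Theta\|^2$.  Write $\zeta_{R,x}$ for the cutoff centered
at $x$.  The energy is at most a constant times
$$
\E\Bigl[w_0\,\zeta_{R,0}^2\sum_x\rho_R(x)\,q_x\Bigr]
=\E\Bigl[q_0\sum_x\rho_R(x)\,w_{-x}\,\zeta_{R,-x}^2\Bigr].
$$
If any term of the last sum is non-zero, the cutoff forces the sum of
$w$ over $[-2R,2R]^2$ to be at most $CR^2$.  So the last sum is at most
$C$, and the claim is proved.
\end{proof}

We will use Proposition~\ref{closed} in the following form.

\begin{prop}
\label{liminf}
Let $O\subset\R^2$ be open.  Along a sequence $N\to\infty$, let
$\Lambda$ be finite sets that eventually contain $NK\cap\Z^2$ for each
compact $K\subset O$, and let $\eta_N$ satisfy
$\D_\Lambda(\eta_N)\le1$.  Define $v_N$ by \eqref{vdef}.  Suppose that
the discrete gradients $N\,\E\nabla v_N(\lfloor Ny\rfloor)$ converge
weakly in $L^{3/2}_{\rm loc}(O)$ to $\xi(y)$.  Then
$\int_Oa(\xi(y))\,dy\le1$.
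\end{prop}

\begin{proof}
Set $D\eta_N=0$ on bonds not supported in $\Lambda$.  Let $Q$ be a
square with closure in $O$, and let $\D_Q$ be the part of the energy
coming from moves with position in $NQ$.  For a bond $\beta$ leaving
position $0$, define
$$
\Theta_N(\beta)=\frac1{N|Q|}\sum_{x\in NQ\cap\Z^2}D\eta_N(\beta+x),
$$
where $\beta+x$ is the translate of $\beta$.  By the Cauchy--Schwarz
inequality, $|Q|\,\|\Theta_N\|^2\le(1+o(1))\D_Q$.  Let $\Theta$ be a
weak subsequential limit.

Consider a closed path of a fixed shape.  Its translates by
$x\in NQ$ are eventually supported in $\Lambda$, and $D\eta_N$ sums to
zero along each of them.  Its bonds have boundedly different
positions, so the sum of $\Theta_N$ along it reduces to $O(N)$ terms
near the boundary of $NQ$.  By Cauchy--Schwarz again, this sum is
$O(N^{-1/2})$ in $L^2$.  Hence $\Theta$ is closed.

The expected sum along the paths $\gamma$ is a bounded linear
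functional on $\Hs$, so it passes to the weak limit.  For $e$ in $NQ$,
the sum of $D\eta_N$ along $\gamma$ is $\nabla_ev_N$, unless one of the
sets $S^\pm$ at an endpoint of $e$ reaches $\Lambda^c$.  That event has
probability $O(e^{-cN})$ and is negligible by the $L^{3/2}$ bounds.  So
the tilt of $\Theta$ is the average $\xi_Q$ of $\xi$ over $Q$, and
Proposition~\ref{closed} gives
$$
|Q|\,a(\xi_Q)\le\liminf\D_Q .
$$
Sum over disjoint squares, let their size tend to $0$, and apply
Fatou's lemma.
\end{proof}

\section{The Typical Fluctuation}
\label{sec-typical}

We first bound the variances from above.  We then find a divergence
that accounts for almost all of the variance, and deduce Gaussianity
from \eqref{parts}.  Write
$$
X=X_N(\psi)=N^{-2}\sum_x\psi_N(x)h(x),
$$
where $\psi_N(x)=\psi(x/N)+O(1/N)$.  Fix a square $B$ centered at $0$
whose interior contains the support of $\psi$, and also the closure of
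$U$ in the case of Theorem~\ref{mainthm}.  For a random function $g$ on
the vertices or edges of $NB$, set
$$
\|g\|_B=\Bigl(N^{-2}\sum\E|g|^{3/2}\Bigr)^{2/3}.
$$

\subsection*{A formula for the variance}
Let $\Lambda$ be finite, and let $\Omega$ be an event, determined by
the heights off $\Lambda$, on which no vertex of $NB$ is frozen.  Set
$$
\sigma_N^2=\E\bigl[1_\Omega(X-\E_\Lambda X)^2\bigr].
$$
We seek an upper bound, so we may assume $\sigma_N>0$.

Single moves connect all height functions with given values off
$\Lambda$.  By \eqref{parts}, the map from $f$ to the divergence of its
exact function is therefore symmetric, and its kernel consists of the
constants.  So there is an exact $\eta$ with
$\sigma_N\,\delta\eta=1_\Omega(X-\E_\Lambda X)$, and we take it to
vanish off $\Omega$.  Proposition~\ref{formula} gives
$\D_\Lambda(\eta)=1$.

Define $v$ by \eqref{vdef}, and let $v_B$ be its average over $NB$.  By
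\eqref{grad} and the Poincar\'e inequality,
\begin{equation}
\label{poincare}
\|\nabla v\|_B\le C/N,\qquad\|v-v_B\|_B\le C.
\end{equation}
By \eqref{parts} and \eqref{average},
$$
\sigma_N=\E[X\delta\eta]=N^{-2}\sum_y\psi_N(y)\,
\E\sum_{y\in T\subset\Lambda}\frac{2r_T}{|T|}\sum_{x\in T}v(x).
$$
Replacing $v(x)$ by $v(y)$ costs $O(1/N)$, by \eqref{runs} and
\eqref{grad}.  In both of our applications, at most one vertex of
$\Lambda^c$ will lie within distance $cN$ of the support of $\psi_N$.
Dropping the condition $T\subset\Lambda$ then costs
$O(N^{-2/3}\|v\|_B)$, by H\"older's inequality.  What remains is
$N^{-2}\sum_y\psi_N(y)\E[\varrho_yv(y)]$.

Write $v=(v-v_B)+v_B$.  In the first part we may replace $\varrho_y$ by
$\bar\varrho$ at a cost of $o(1)$.  To see this, cut $NB$ into squares
of side $\varepsilon N$.  Replacing $v$ and $\psi_N$ by their averages
on each square costs $O(\varepsilon)$, by the Poincar\'e inequality,
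and the average of $\varrho$ on each square tends to $\bar\varrho$ in
$L^3$.  We conclude that
\begin{equation}
\label{master}
\sigma_N=\bar\varrho\,N^{-2}\sum_y\psi_N(y)\,\E[v(y)-v_B]
+\E[v_BY_N]+o(1)+O(N^{-2/3}\|v\|_B),
\end{equation}
where $Y_N=N^{-2}\sum_y\psi_N(y)\varrho_y$.

\subsection*{The upper bound in a domain}
Conditioning on fewer heights can only increase the mean conditional
variance, so we may enlarge $\Lambda_N$.  Let
$\ell=\lfloor N^{1/10}\rfloor$, and let $\Lambda$ consist of the
vertices of $2NB$ other than the {\it pins} $\ell\Z^2\setminus NU$.  If
a vertex of $NB$ is frozen, it lies on a monotone geodesic between two
vertices of $\Lambda^c$ at distance at least $\ell$.  By \eqref{runs}
this has probability $O(e^{-c\ell})$.  Since
$|X-\E_\Lambda X|\le CN$, we may take $\Omega$ to be the complementary
event, and then $\E Z_N^2\le\sigma_N^2+o(1)$.

The function $v$ vanishes at the pins.  By \eqref{poincare}, its
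restriction to the vertices farther than $2\ell$ from $NU$ has norm
$O(\ell^3/N)$.  It follows that $\|v\|_B\le C$.  Also
$Y_N\to\bar\varrho\int\psi$ in $L^3$, so \eqref{master} becomes
$$
\sigma_N=\bar\varrho\int\psi(y)\,\E v(\lfloor Ny\rfloor)\,dy+o(1).
$$
By Rellich's theorem, every subsequence has a further subsequence along
which $\E v(\lfloor Ny\rfloor)$ converges to some
$\bar v\in W^{1,3/2}(B)$ that vanishes outside the closure of $U$.
Proposition~\ref{liminf} gives $\int_Ua(\nabla\bar v)\le1$.  Since $U$
is Lipschitz, $\bar v\in H^1_0(U)$, and \eqref{Adef} gives
$\bar\varrho\int\psi\bar v\le\sigma_U(\psi)$.  Therefore
\begin{equation}
\label{upperU}
\limsup\E Z_N^2\le\sigma_U(\psi)^2 .
\end{equation}

\subsection*{The upper bound in the plane}
Now let $\int\psi=0$.  We will use a single pin at the origin, and we
must first check that it reveals nothing.  Let
$\Lambda^R=[-R,R]^2\cap\Z^2$ and $\Lambda=\Lambda^R\setminus\{0\}$.  We
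claim that for fixed $x$,
\begin{equation}
\label{pin}
\E_\Lambda[h(x)-h(0)]\to s\cdot x\quad\text{in probability as }R\to\infty.
\end{equation}

Let $\eta_0(m)$ be a function of the position that equals $1$ within
distance $R^{1/4}$ of the origin, equals $0$ beyond distance $R^{1/2}$,
and is affine in $\log|x(m)|$ in between.  Then
$\D_{\Lambda^R}(\eta_0)=O(1/\log R)$.  Apply \eqref{parts} in
$\Lambda^R$ with $F=1\{h(y)>t\}$, where $t$ is any function of the
heights off $\Lambda^R$.  For fixed $y$ it gives
$$
\mu\bigl(y\text{ is a local minimum and }h(y)=t\bigr)=O\bigl((\log R)^{-1/2}\bigr).
$$
The set $S^-(0)$ is finite and contains a local minimum $y$, for which
$h(y)=h(0)-|y|$.  Hence the largest atom of the conditional law of
$h(0)$ tends to $0$ in probability.

Given the heights off $\Lambda^R$, let $\phi(t)$ be the conditional
mean of $h(x)-h(0)$ when $h(0)=t$.  Increasing $t$ is the same as
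lowering the outer boundary values, so by monotonicity in the boundary
values $\phi$ is non-increasing.  The same argument at $x$ shows that
$h(x)-h(0)$ and $h(x)$ have non-negative conditional covariance.
Therefore, conditionally,
$$
-\operatorname{Cov}\bigl(h(x)-h(0),h(0)\bigr)
\le\operatorname{Var}\bigl(h(x)-h(0)\bigr)\le|x|^2 .
$$
For conditionally independent copies $t,t'$ of $h(0)$, this says that
$|\phi(t)-\phi(t')|\,|t-t'|$ has mean at most $2|x|^2$.  But
$|t-t'|\to\infty$ in probability and $\phi$ is bounded, so the
conditional variance of $\phi(h(0))$ tends to $0$.  Its conditional
mean tends to $s\cdot x$ by tail triviality.  This proves \eqref{pin}.

Choose $R=R(N)$ so large that
$\operatorname{Var}X=\sigma_N^2+o(1)$, where $\Omega$ is the event that
no vertex within distance $N^2$ of the origin is frozen.  Since
$v(0)=0$, averaging over nearly straight paths from the origin gives
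$v_B=\sum_e\vartheta_e\nabla_ev$, with $e$ in $NB$ and
$|\vartheta_e|\le C/(1+\operatorname{dist}(e,0))$.  Let $W^*$ be the
supremum of the averages of $W_e^2$ over squares centered at $0$.  By
the maximal ergodic theorem $W^*\in L^3$.  Summing over dyadic annuli,
$$
v_B^2\le CW^*\log N\,\sum_eW_e^{-2}(\nabla_ev)^2 .
$$
Thus \eqref{grad} gives $\|v\|_B\le C\sqrt{\log N}$ and
$$
\E[v_BY_N]^2\le C\epsilon_N,\qquad\text{where}\quad
\epsilon_N=\E[W^*Y_N^2]\log N .
$$

The variable $Y_N$ is the convolution of the stationary field $\varrho$
with a dilate of a smooth kernel of integral $0$.  The
Littlewood--Paley square function of such a kernel is bounded on
$L^3(\R^2)$ \cite[Chapter I]{St}.  Apply this to
$\varrho_{\lfloor y\rfloor}$ restricted to a large square, take
expectations, and divide by the area.  Rounding the center of the
kernel to a lattice point changes the convolution by $O(1/N)$ in $L^3$,
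so we obtain
$$
\int_2^\infty Y_N^2\,\frac{dN}N\in L^{3/2}(\mu),
\qquad\text{and hence}\qquad
\int_2^\infty\epsilon_N\,\frac{dN}{N\log N}<\infty .
$$
It follows that $\epsilon_N\to0$ outside a set $\mathcal E$ of the kind
described in Theorem~\ref{plane}.  Because $\sqrt{\epsilon_N}$ is a
seminorm in $\psi$, one set serves any finite-dimensional space of test
functions.

Outside $\mathcal E$, only the first term of \eqref{master} survives.
Along subsequences, $\E[v(\lfloor Ny\rfloor)-v_B]$ converges locally to
a function $\bar v$ on $\R^2$.  Proposition~\ref{liminf}, with
$O=\R^2\setminus\{0\}$, gives $\int a(\nabla\bar v)\le1$.  Gradients of
functions in $C_c^\infty(\R^2)$ are dense among square-integrable
gradients, and so
\begin{equation}
\label{upperplane}
\limsup_{N\notin\mathcal E}\operatorname{Var}X\le\sigma_{\R^2}(\psi)^2 .
\end{equation}

\subsection*{Gaussianity}
The rest of the proof is the same for both theorems.  For
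Theorem~\ref{mainthm}, let $\Lambda=\Lambda_N$ and $Z=Z_N$.  For
Theorem~\ref{plane}, let $U=\R^2$, let $\Lambda$ be the box of radius
$N^2$, let $Z=X-\E X$, and keep $N$ outside $\mathcal E$.  Write
$\sigma=\sigma_U(\psi)$.

Given $\varepsilon>0$, choose $u\in C_c^\infty(U)$ such that both
$2\int\psi u-\int\nabla u\cdot A\nabla u$ and $\int\psi u$ are within
$\varepsilon$ of $\sigma^2$.  For a pair of correctors
$\chi=(\chi_1,\chi_2)$, set
$$
\eta(m)=\frac1{\bar\varrho}\Bigl(u\bigl(x(m)/N\bigr)
+\frac1N\nabla u\bigl(x(m)/N\bigr)\cdot\chi(m)\Bigr).
$$
By Proposition~\ref{formula}(c) and \eqref{runs}, the term of
$\D_\Lambda(\eta)$ involving $k_\Lambda$ is exponentially small.
Taylor's theorem then gives
$$
\D_\Lambda(\eta)\to\bar\varrho^{\,-2}\int\|\nabla u(y)\cdot(Dx+D\chi)\|^2\,dy .
$$
The minimizer in the cell problem is linear in $\xi$, so we can choose
$\chi$ to make this limit at most
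$\int\nabla u\cdot A\nabla u+\varepsilon$.

Set
$$
\Gamma=\sum_{T\subset\Lambda}r_T\,\eta(h,T)\bigl(X(h^T)-X(h)\bigr).
$$
Up to an error $O(1/N)$ in $L^1$, this equals
$N^{-2}\sum_y\psi_N(y)u(y/N)\varrho_y/\bar\varrho$.  By the ergodic
theorem, $\Gamma\to\int\psi u$ in $L^1$.  Now \eqref{parts} gives
$\E[Z\delta\eta]=\E\Gamma$.  Combining this with
Proposition~\ref{formula} and with \eqref{upperU} or
\eqref{upperplane}, we get
\begin{equation}
\label{approx}
\limsup\E(Z-\delta\eta)^2\le
\sigma^2-2\int\psi u+\int\nabla u\cdot A\nabla u+\varepsilon\le2\varepsilon .
\end{equation}
The same expansion shows that
$\liminf\E Z^2\ge\sigma^2-2\varepsilon$, so the variances converge.

Finally, let $\varphi(t)=\E_\Lambda e^{itZ}$.  Since
$X(h^T)-X(h)=O(|T|/N^2)$, \eqref{parts} gives
$$
\E_\Lambda[e^{itZ}\delta\eta]=it\,\E_\Lambda[e^{itZ}\Gamma]+O(t^2/N^2)
\quad\text{in }L^1 .
$$
By \eqref{approx} we may replace $\delta\eta$ by $Z$, at a cost of at
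most $\sqrt{2\varepsilon}+o(1)$ in $L^1$.  Since $\varepsilon$ is
arbitrary,
$$
\E\bigl|\varphi'(t)+\sigma^2t\,\varphi(t)\bigr|\to0,
$$
uniformly for bounded $t$.  Integrating from $\varphi(0)=1$ shows that
$\varphi(t)\to e^{-\sigma^2t^2/2}$ in $L^1(\mu)$.  This completes the
proofs of Theorems~\ref{mainthm} and~\ref{plane}. \qed

\section{Conjectures and Open Questions}
\label{sec-conj}

The most visible gap in our results is the exceptional set.

\begin{conj}
Theorem~\ref{plane} holds with $\mathcal E$ empty.
\end{conj}

The proof shows that it would be enough to have
$\|Y_N\|_{L^3}=o((\log N)^{-1/2})$.  Thus even a very weak rate in the
ergodic theorem for $\mu_s$ would settle the matter.

\begin{conj}
The surface tension of square ice is twice differentiable on
$(-1,1)^2$, and its Hessian at $s$ is $A(s)$.
\end{conj}

\begin{quest}
Let $H$ be the limit shape of alternating sign matrices.  Do their
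fluctuations inside the arctic curve converge to the free field of the
operator $-\nabla\cdot A(\nabla H)\nabla$?
\end{quest}

The identity behind Proposition~\ref{formula} is algebraic and does not
depend on the boundary values.  What is missing is a version of
\eqref{runs} and \eqref{shapes} that is uniform inside the arctic
curve, together with an analysis of the network near that curve.

\begin{quest}
Is there a sum-of-squares formula for the other disordered six-vertex
models?
\end{quest}

Identity \eqref{laplace} is tied to equal weights, and we do not know
what should replace it.

\section*{Appendix.  Frozen Patches Are Rare}

We postponed the proofs of \eqref{runs} and \eqref{shapes}.  Both rest
on the four functions theorem of Ahlswede and Daykin \cite{AD}.  We use
the following case of it: if a non-negative function $\omega$ on a
distributive lattice satisfies
$\omega(\phi)\omega(\phi')\le\omega(\phi\vee\phi')\omega(\phi\wedge\phi')$,
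then the same inequality holds for its sums over finite sets, with
$\vee$ and $\wedge$ applied to all pairs of elements.  The FKG
inequality is a consequence.

For a height function $\phi$ on a square $Q$, let $\omega(\phi)$ be the
probability that $h=\phi$ on $Q$ up to a constant.  On a larger square,
the height functions whose boundary values are prescribed up to a
constant form a distributive lattice.  Apply the theorem to counting
measure on this lattice.  It shows that the conditional version of
$\omega$ satisfies the hypothesis above.  By tail triviality, so does
$\omega$.

Hence the FKG inequality holds for the field $h-h(z)$, for each vertex
$z$.  If $z$ lies on a geodesic from $x$ to $y$, then the event
$h(y)-h(z)=|y-z|$ is increasing and the event $h(z)-h(x)=|z-x|$ is
decreasing.  By induction, the probability in \eqref{runs} is at most
$((1+\max_i|s_i|)/2)^{|x-y|}$.

Next let $Q=[-d,d]^2$, $\phi_0(x)=-x_1-x_2$, and
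$p_d=\omega(\phi_0)$.  We claim that {\it $p_d$ decays faster than any
exponential in $d$}.  Reflections only change $s$, so the same will
hold for the other three extreme slopes.

Normalize $h(0)=0$.  The function $g=(h-\phi_0)/2$ increases by $0$ or
$1$ in each coordinate direction, so its level lines are edge-disjoint,
non-crossing, monotone dual paths.  By the ergodic theorem, with
probability tending to $1$ we have $g(x)=\lambda\cdot x+o(d)$ uniformly
on $Q$, where $\lambda_i=(1+s_i)/2>0$.  The first $cd$ level lines of
positive level then follow chords of $Q$ to within $o(d)$.  These
chords have length at least $d$ and a fixed direction that is neither
horizontal nor vertical.

Fix an even $k$, and divide these lines into groups of $k$ consecutive
ones.  Some group encloses area at most $Ckd$, with $C$ independent of
$k$.  Hence there are a fixed $j$ and a set $\mathcal Y$ of such
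typical height functions, with $\omega(\mathcal Y)\ge c/d$, on which
the lines $j+1,\dots,j+k$ enclose area at most $Ckd$.  Erase all the
other lines by forming
$$
\mathcal Z=\bigl(\mathcal Y\vee(\phi_0+2j)\bigr)\wedge(\phi_0+2j+2k).
$$
Apply the four functions theorem twice.  Every set that arises consists
of functions with a common value at the origin, and so has weight at
most $1$.  We obtain
$$
\omega(\mathcal Z)\ge p_d^2\,\omega(\mathcal Y).
$$

On the other hand, condition on the boundary values of a member of
$\mathcal Z$.  The surface in $Q$ is then a uniform non-crossing
$k$-tuple of paths with given endpoints.  Let $P$ be the number of all
$k$-tuples of monotone paths with these endpoints.  At least
$Pe^{-o(d)}$ of them are admissible, since we can fan the paths out
near their ends and confine them to disjoint thin corridors in between.

In a member of $\mathcal Z$, at least $k/4$ of the $k/2$ disjoint pairs
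of consecutive paths enclose area at most $4Cd$.  For two independent
uniform paths this has probability at most $e^{-cd}$, with $c$
independent of $k$.  Indeed, their separation is a non-degenerate lazy
random walk conditioned on an event of probability $e^{-o(d)}$, and it
would have to spend half its time in a bounded interval.  Thus
$\omega(\mathcal Z)\le e^{-ckd/4+o(d)}$.  Since $k$ is arbitrary, the
claim follows.

We can now prove \eqref{shapes}.  The set $S=S^\pm(0)$ meets each
closed quadrant in a Young diagram.  Let $n$ be the length of its
longest arm along the axes, and fix a small $\varepsilon>0$.  There are
at most $C^n$ possible sets $S$.  If $S$ contains a square of side
$\varepsilon n$ with a corner at the origin, the claim shows that its
probability decays faster than any exponential in $n$.  The number of
remaining sets is at most
$$
\Biggl(\sum_{i\le\varepsilon n+1}\binom{n+1}{i}^2\Biggr)^4,
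$$
as one sees from the Frobenius coordinates of the four diagrams, and by
\eqref{runs} each has probability at most $e^{-cn}$.  When
$\varepsilon$ is small enough in terms of $\alpha$, both contributions
to \eqref{shapes} are summable.

\end{document}
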